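\documentclass[12pt,a4paper]{amsart}
\usepackage[hmargin=28mm,vmargin=25mm]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{ThmIntro}{Theorem}
\newtheorem{PropIntro}[ThmIntro]{Proposition}
\newtheorem{CorIntro}[ThmIntro]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title{A Banach space for which expanders are the only obstruction}
\author{Claude}
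\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a separable reflexive Banach space into which a locally finite metric space coarsely embeds if and only if it contains no weakly embedded expander. More generally, a metric space contains no weakly embedded expander exactly when it coarsely embeds into a Banach space satisfying a Poincar\'e inequality on every expander. The embedding is equivariant, so finitely generated groups without expanders are characterized by their proper affine actions. The same method shows that every finitely generated group acts properly on a Banach space satisfying a Poincar\'e inequality on some expander.
\end{abstract}
\maketitle

\section{Introduction}

Arzhantseva and Tessera \cite{AT1} discovered that expanders do not account for all failures of coarse embeddability. Their relative expanders are graphs of bounded degree that contain no weakly embedded expander, and yet embed into no Hilbert space, no $L^p$-space and no uniformly curved Banach space. Box spaces of free groups \cite{DK} and finitely generated groups \cite{AT2} can also fail to embed into a Hilbert space without containing expanders. So the absence of expanders gives no embedding into the classical targets, and one may ask whether it gives an embedding at all.\smallskip

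\emph{Is there a Banach space for which weakly embedded expanders are the only obstruction to coarse embeddability?}\smallskip

We show that there is. Let us first fix the terminology. Banach spaces are real, and balls are closed.\smallskip

\noindent{\bf Coarse embedding.} A map $f\colon X\to Y$ of metric spaces is a \emph{coarse embedding} if
$\rho_-(d(x,y))\le d(f(x),f(y))\le\rho_+(d(x,y))$ for some nondecreasing functions $\rho_\pm\colon[0,\infty)\to[0,\infty)$ with $\rho_-(t)\to\infty$ as $t\to\infty$. A metric space is \emph{locally finite} if its balls are finite.\smallskip

\noindent{\bf Weakly embedded expander.} An \emph{expander} is a sequence of finite graphs $Z_n$ of bounded degree, with $|Z_n|\to\infty$ and Cheeger constants $\min_{0<|A|\le|Z_n|/2}|\partial A|/|A|$ bounded away from $0$. It \emph{weakly embeds} into $X$ if there are uniformly Lipschitz maps $\phi_n\colon Z_n\to X$ such that, for each $R>0$,
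$$\max_{z\in Z_n}\frac{|\phi_n^{-1}(B(\phi_n(z),R))|}{|Z_n|}\longrightarrow0 .$$

\noindent{\bf Weighted graph.} This is a finite set $\Omega$ with a symmetric probability measure $p$ on $\Omega\times\Omega$ whose support is a connected graph on $\Omega$. Let $\pi$ be the marginal of $p$. For a map $f$ from $\Omega$ to a seminormed space, put
$$\VV(f)=\sum_{u,v}\pi(u)\pi(v)\|f(u)-f(v)\|^2,\qquad \EE(f)=\sum_{u,v}p(u,v)\|f(u)-f(v)\|^2 .$$
Let $\gamma=\gamma(\Omega)$ be the least number $\ge1$ such that $\VV(f)\le\gamma\,\EE(f)$ for all real-valued $f$, hence for all Hilbert-valued $f$. A connected graph of degree $\le d$ is weighted by letting $p(u,v)=1/(d|\Omega|)$ for adjacent $u,v$ and adding mass on the diagonal to make $\pi$ uniform. By the Cheeger inequality \cite{HLW}, $\gamma$ is bounded along every expander.\smallskip

\noindent{\bf Spectral space.} We call a normed space $E$ \emph{spectral with constant $C$} if
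$$\VV(f)\le C\,\gamma(\Omega)^3\,\EE(f)$$
for every weighted graph $\Omega$ and every $f\colon\Omega\to E$. Such a space contains no weakly embedded expander: under a $K$-Lipschitz map, half of the vertices land within distance $K\sqrt{2C\gamma^3}$ of the image of one vertex.\smallskip

Here is our main theorem.

\begin{ThmIntro}\label{thm:main}
There is a separable reflexive spectral Banach space $\U$ such that a locally finite metric space coarsely embeds into $\U$ if and only if it contains no weakly embedded expander.
\end{ThmIntro}

The difficulty is that a Banach space containing $X$ also contains all linear combinations of points of $X$, and these may form expanders even if $X$ does not. Our idea is to start from the $\ell^1$-norm, which is spectral but does not see the metric of $X$, and to add one seminorm for each scale in a rapidly increasing sequence. The seminorm at scale $r$ only sees mass that is concentrated in balls of radius about $r$. At most scales, a given vector splits into well separated clusters and a diffuse part that this seminorm ignores. An expander made of vectors thus becomes an expander made of configurations of points of $X$, to which the hypothesis on $X$ can be applied. The $\ell^1$-norm pays for the few scales at which the splitting fails.

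\subsection{Arbitrary metric spaces and group actions}
If the target may depend on the space, no finiteness assumption is needed, and the embedding is equivariant.

\begin{ThmIntro}\label{thm:general}
For a metric space $X$, the following are equivalent.
\begin{itemize}
\item[(i)] $X$ contains no weakly embedded expander.
\item[(ii)] $X$ coarsely embeds into a Banach space that contains no weakly embedded expander.
\item[(iii)] $X$ coarsely embeds into a Banach space $E$ that is spectral with constant $700$, by a map that is equivariant for an affine isometric action on $E$ of the isometry group of $X$.
\end{itemize}
\end{ThmIntro}

The best earlier converses that we know are due to Ostrovskii \cite{O1} and Tessera \cite{Te}. They characterize non-embeddability by Poincar\'e inequalities for general measures on far-apart pairs of points. Such inequalities need not come from expanders, as \cite{AT1} shows. Brown and Guentner \cite{BG} embed every space of bounded geometry into a reflexive space, but that target contains all expanders.

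For groups we get a characterization in the style of the Haagerup property.

\begin{CorIntro}\label{cor:groups}
A finitely generated group contains no weakly embedded expander if and only if it has a metrically proper affine isometric action on a spectral Banach space.
\end{CorIntro}

This applies to all finitely generated linear groups, since they coarsely embed into a Hilbert space \cite{GHW}. In particular it applies to cocompact lattices in $\mathrm{SL}_3(\mathbb{Q}_p)$, which fix a point in every Banach space of nontrivial type \cite{La}.

\subsection{Relative expanders}
It is asked in \cite[\S8]{AT1} into which Banach spaces relative expanders can be embedded. Standard reasons for a Banach space to contain no expander are that it is uniformly curved, or that its unit ball embeds uniformly into a Hilbert space \cite[Theorem A.1]{Oz}. More recently, Property (H) of Kasparov and Yu has also been shown to exclude expanders \cite{BGL}. Neither of the first two reasons applies to $\U$.

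\begin{CorIntro}\label{cor:relative}
The box space of \cite[Theorem 7.1]{AT1} coarsely embeds into $\U$. The space $\U$ is not uniformly curved, and its unit ball does not embed uniformly into a Hilbert space.
\end{CorIntro}

Thus a Banach space can satisfy a Poincar\'e inequality on every expander and still contain relative expanders.

\subsection{Groups that contain expanders}
Some finitely generated groups do contain expanders \cite{Gr,Osa}, and these cannot act properly on a spectral space. On the other hand, every finitely generated group acts properly on a reflexive space \cite{BG,HP}. We show that one can always keep a Poincar\'e inequality on some expander.

\begin{ThmIntro}\label{thm:allgroups}
For every finitely generated group $\Gamma$, there are a Banach space $E$ with a metrically proper affine isometric action of $\Gamma$, an expander $(Z_n)$ and a constant $C$ such that $\VV(f)\le C\,\EE(f)$ for all $n$ and all $f\colon Z_n\to E$.
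\end{ThmIntro}

\subsection{Configurations of points}
All these results rest on one intermediate notion. Let $\R[X]$ be the space of finitely supported real functions on $X$. A set is \emph{$b$-separated} if its distinct points are at distance $>b$, and $\alpha\in\R[X]$ is $b$-separated if its support is. If $\alpha,\alpha'$ are $2t$-separated, then the pairs $(x,y)\in\supp\alpha\times\supp\alpha'$ with $d(x,y)\le t$ form a partial matching. Hence
$$\Delta_t(\alpha,\alpha')^2:=\|\alpha\|_2^2+\|\alpha'\|_2^2-2\sum_{d(x,y)\le t}\big(\alpha(x)\alpha'(y)\big)_+$$
is nonnegative. The number $\Delta_t(\alpha,\alpha')$ is the $\ell^2$-distance once nearby atoms of the same sign have been identified. For a family $\alpha=(\alpha_u)_{u\in\Omega}$ indexed by a weighted graph, put
\begin{gather*}
V_R(\alpha)=\sum_{u,v}\pi(u)\pi(v)\Delta_R(\alpha_u,\alpha_v)^2,\qquad
D_t(\alpha)=\sum_{u,v}p(u,v)\Delta_t(\alpha_u,\alpha_v)^2,\\
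M(\alpha)=\sum_u\pi(u)\|\alpha_u\|_1^2 .
\end{gather*}
Let $\GG$ be a class of weighted graphs, with constants $A(\Omega)\ge1$ for $\Omega\in\GG$. We say that $(\GG,A)$ \emph{controls configurations in $X$} if for all $t,\eps>0$ there is $R=R(t,\eps)\ge t$ such that
\begin{equation}\label{eq:control}
V_R(\alpha)\le A(\Omega)\big(D_t(\alpha)+\eps M(\alpha)\big)
\end{equation}
for all $\Omega\in\GG$ and all families $(\alpha_u)_{u\in\Omega}$ of $2R$-separated elements of $\R[X]$.

\begin{PropIntro}\label{prop:config}
If $X$ contains no weakly embedded expander, then the class of all weighted graphs, with $A(\Omega)=\gamma(\Omega)$, controls configurations in $X$.
\end{PropIntro}

\begin{PropIntro}\label{prop:linear}
Suppose that $(\GG,A)$ controls configurations in $X$. Then there are a Banach space $E$, an affine isometric action of the isometry group of $X$ on $E$, and an equivariant coarse embedding $X\to E$, such that
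$$\VV(f)\le700\,A(\Omega)\gamma(\Omega)^2\,\EE(f)\qquad\text{for all }\Omega\in\GG\text{ and }f\colon\Omega\to E.$$
\end{PropIntro}

\subsection{Organization}
The lemmas on $\ell^1$, on partitions and on the seminorms are collected in \S\ref{sec:prelim}. Propositions \ref{prop:config} and \ref{prop:linear} are proved in \S\ref{sec:config} and \S\ref{sec:linear}. Theorems \ref{thm:main} and \ref{thm:general} and their corollaries follow in \S\ref{sec:main}, and Theorem \ref{thm:allgroups} in \S\ref{sec:groups}. We end with some questions.

\section{Preliminaries}\label{sec:prelim}

We use the standard fact that there are constants $d_0$ and $h_0>0$ such that every finite set carries a graph of degree $\le d_0$ in which $|\partial A|\ge h_0|A|$ whenever $A$ contains at most half of the vertices (see e.g.\ \cite[\S2]{Di}).

\subsection{A Poincar\'e inequality in $\ell^1$}
The next lemma is a known instance of Matou\v{s}ek's extrapolation \cite{Ma}; see \cite{Na} for general results of this kind.

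\begin{lem}\label{lem:l1}
Let $\Omega$ be a weighted graph and $f\colon\Omega\to\R[X]$. There is $c\in\R[X]$ such that
$$\sum_u\pi(u)\|f(u)-c\|_1^2\le2\gamma^2\sum_{u,v}p(u,v)\|f(u)-f(v)\|_1^2 .$$
\end{lem}

\begin{proof}
Let $I$ be the sum on the right. The function $\sigma(s)=\operatorname{sign}(s)|s|^{1/2}$ satisfies $|\sigma(s)-\sigma(s')|^2\le2|s-s'|$. By the intermediate value theorem in each coordinate, we can choose $c\in\R[X]$ such that $g(u)=\sigma\circ(f(u)-c)\in\ell^2(X)$ has mean zero for $\pi$. Put $n(u)=\|f(u)-c\|_1=\|g(u)\|_2^2$. The mean of $n$ is
$$\tfrac12\VV(g)\le\gamma\sum_{u,v}p(u,v)\|f(u)-f(v)\|_1\le\gamma\sqrt I ,$$
and its variance is $\frac12\VV(n)\le\frac12\gamma I$. So the mean of $n^2$ is at most $2\gamma^2I$.
\end{proof}

\subsection{Partitions of a space without expanders}
Given a partition $\PP$ of $X$, we write $x\sim y$ if $x$ and $y$ lie in the same part. By a \emph{$t$-local measure} we mean a finitely supported symmetric probability measure $w$ on $\{(x,y)\in X\times X: d(x,y)\le t\}$. Its marginal is denoted by $m$. We call $w$ \emph{$h$-expanding} if $w(A\times A^c)\ge h\,m(A)$ whenever $m(A)\le\frac12$.

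The following two lemmas use classical devices: degree reduction by replacing vertices with expanders \cite{PY}, and repeated removal of sparse cuts \cite{KVV}.

\begin{lem}\label{lem:conc}
Suppose that $X$ contains no weakly embedded expander. For all $t,h,\eps>0$ there is $R$ such that $(m\otimes m)\{d(x,y)>R\}\le\eps$ for every $h$-expanding $t$-local measure.
\end{lem}

\begin{proof}
Otherwise there are $h$-expanding $t$-local measures $w_n$ with $(m_n\otimes m_n)\{d>n\}>\eps$. We first claim that
\begin{equation}\label{eq:diffuse}
\sup_x m_n(B(x,s))\longrightarrow0\qquad\text{for every }s>0 .
\end{equation}
Suppose that $m_n(B(x_n,s))\ge c>0$ for infinitely many $n$, and let $A_k=B(x_n,s+kt)$. Then
$$m_n(A_{k+1})-m_n(A_k)\ge w_n(A_k\times A_k^c)\ge h\min\{c,\,1-m_n(A_k)\}.$$
So $m_n(A_k)\ge1-\eps/2$ for some $k$ depending only on $h,c,\eps$. This gives $(m_n\otimes m_n)\{d>2(s+kt)\}\le\eps$, which is false for large $n$. The claim follows.

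Fix $n$ and drop it from the notation. Take $N$ so large that $Nw(x,y)\ge1$ on the support of $w$. Let $Z$ be the set of triples $(x,y,i)$ with $1\le i\le\lceil Nw(x,y)\rceil$, and put $\phi(x,y,i)=x$. The fibre $C_x=\phi^{-1}(x)$ satisfies $Nm(x)\le|C_x|\le2Nm(x)$. On each fibre put a graph of degree $\le d_0$ and expansion $h_0$, and join $(x,y,i)$ to $(y,x,i)$ whenever $x\ne y$. The graph $Z$ has degree $\le d_0+1$, and $\phi$ is $t$-Lipschitz.

Let $S\subseteq Z$ with $|S|\le|Z|/2$. Let $A$ be the set of $x$ such that $S$ contains more than half of $C_x$, and let $S'=\phi^{-1}(A)$. Expansion of the fibres gives $|S\triangle S'|\le|\partial S|/h_0$. The edges between different fibres form a matching, so
\begin{align*}
|\partial S|+|S\triangle S'|\ge|\partial S'|&\ge Nw(A\times A^c)\\
&\ge\tfrac h2\min\{|S'|,|Z\setminus S'|\}\ge\tfrac h2\big(|S|-|S\triangle S'|\big).
\end{align*}
Hence the Cheeger constant of $Z$ is bounded below in terms of $h$ and $h_0$. The preimage of a ball $B$ contains a proportion at most $2m(B)$ of $Z$. By \eqref{eq:diffuse}, the sizes of these graphs tend to infinity and they form a weakly embedded expander, a contradiction.
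\end{proof}

\begin{lem}\label{lem:partition}
Suppose that $X$ contains no weakly embedded expander. For all $t>0$ and $0<\eps<1$ there is $R\ge t$ such that, for every $t$-local measure $w$, some partition of $X$ satisfies
$$w\{x\not\sim y\}\le\eps\qquad\text{and}\qquad(m\otimes m)\{x\sim y,\ d(x,y)>R\}\le\eps .$$
\end{lem}

\begin{proof}
Put $\ell=\lceil\log_2(1/\eps)\rceil$ and $h=\eps/(2\ell)$, and let $R\ge t$ be given by Lemma \ref{lem:conc}. Start with the trivial partition. As long as there are a part $P$ with $m(P)>\eps$ and a subset $A\subseteq P$ with
$$m(A)\le m(P)/2\qquad\text{and}\qquad w(A\times(P\setminus A))<h\,m(A),$$
replace $P$ by $A$ and $P\setminus A$. The process stops because $m$ has finite support. A point lies in the piece $A$ at most $\ell$ times, so at the end $w\{x\not\sim y\}\le2h\ell=\eps$.

Let $P$ be a final part. If $m(P)>\eps$, restrict $w$ to $P\times P$, add mass on the diagonal to make the marginal equal to $m|_P$, and divide by $m(P)$. The result is $h$-expanding. By Lemma \ref{lem:conc}, the pairs in $P\times P$ at distance $>R$ have $(m\otimes m)$-measure at most $\eps\,m(P)^2\le\eps\,m(P)$. If $m(P)\le\eps$, then all of $P\times P$ has measure at most $\eps\,m(P)$. Now sum over $P$.
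\end{proof}

\subsection{A seminorm for each scale}
For $r>0$ and $\xi\in\R[X]$, define
$$N_r(\xi)=\sup_\Phi\Big\|\sum_x\xi(x)\Phi(x)\Big\| ,$$
where $\Phi$ ranges over the $\frac1r$-Lipschitz maps from $X$ to the unit ball of $\ell^2$ such that $\Phi(x)\perp\Phi(y)$ whenever $d(x,y)>4r$. This is a seminorm, invariant under the isometries of $X$. We have
\begin{gather}
N_r(\xi)^2\le\sum_{d(x,y)\le4r}|\xi(x)||\xi(y)|\le\|\xi\|_1^2,\label{eq:N1}\\
\min\{1,d(x,y)/r\}\le N_r(\delta_x-\delta_y)\le d(x,y)/r .\label{eq:N2}
\end{gather}
The lower bound comes from the scalar map $\Phi=(1-d(\cdot,x)/r)_+$. On separated vectors, $N_r$ can be compared with $\Delta_t$.

\begin{lem}\label{lem:compare}
Let $\alpha,\alpha'$ be $4r$-separated. Then
\begin{itemize}
\item[(a)] $\Delta_{2r}(\alpha,\alpha')\le N_r(\alpha-\alpha')$;
\item[(b)] $N_r(\alpha-\alpha')\le\sqrt2\,\Delta_t(\alpha,\alpha')+(t/r)\|\alpha'\|_1$ for every $0<t\le2r$.
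\end{itemize}
\end{lem}

\begin{proof}
(a) Divide $\supp\alpha\cup\supp\alpha'$ into the sets $\{x,y\}$ with $x\in\supp\alpha$, $y\in\supp\alpha'$, $d(x,y)\le2r$, and singletons. These sets $K$ have diameter $\le2r$ and mutual distances $>2r$. Let $\phi_K=(1-d(\cdot,K)/r)_+$. These functions have disjoint supports of diameter $\le4r$. If $\phi_K(z)>0$ and $\phi_{K'}(z')>0$ with $K\ne K'$, then
$$d(z,z')\ge2r-d(z,K)-d(z',K')=r\big(\phi_K(z)+\phi_{K'}(z')\big).$$
So $\Phi=(\phi_K)_K$ is admissible in the definition of $N_r$. It gives
$$N_r(\alpha-\alpha')^2\ge\|\alpha\|_2^2+\|\alpha'\|_2^2-2\sum_{d(x,y)\le2r}\alpha(x)\alpha'(y)\ge\Delta_{2r}(\alpha,\alpha')^2 .$$

(b) Summing over the pairs with $d(x,y)\le t$ and $\alpha(x)\alpha'(y)>0$, write
$$\alpha-\alpha'=\sum\alpha'(y)(\delta_x-\delta_y)+\zeta-\zeta' ,$$
where $\zeta'$ is the restriction of $\alpha'$ to its unpaired points. Then $\supp\zeta\subseteq\supp\alpha$ and $\|\zeta\|_2^2+\|\zeta'\|_2^2=\Delta_t(\alpha,\alpha')^2$. Bound the sum by \eqref{eq:N2}. By \eqref{eq:N1}, $N_r(\zeta)\le\|\zeta\|_2$ and $N_r(\zeta')\le\|\zeta'\|_2$.
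\end{proof}

A vector with few pairs of points at intermediate distances is close to a separated one. This is a finite form of the concentration-compactness principle of Lions \cite{Li}.

\begin{lem}\label{lem:cluster}
Let $0<2a\le b$, let $\xi\in\R[X]$, and put $Q=\sum_{a<d(x,y)\le2b}|\xi(x)||\xi(y)|$. There is a $b$-separated $\alpha\in\R[X]$ such that $\|\alpha\|_1\le\|\xi\|_1$ and, for all $0<r\le b/8$,
$$N_r(\xi-\alpha)\le\frac ar\|\xi\|_1+\big(\sqrt Q\,\|\xi\|_1\big)^{1/2}.$$
\end{lem}

\begin{proof}
View $\xi$ and $|\xi|$ as measures. Call $x\in\supp\xi$ \emph{good} if $|\xi|(B(x,2b)\setminus B(x,a))\le\sqrt Q$. By Markov's inequality, the points that are not good have total $|\xi|$-mass at most $\sqrt Q$. Let $C$ be a maximal $b$-separated set of good points. The balls $B(c,a)$, $c\in C$, are disjoint. Let $\xi_1$ be the restriction of $\xi$ to their union, and put
$$\xi_2=\xi-\xi_1,\qquad\alpha=\sum_{c\in C}\xi(B(c,a))\,\delta_c .$$
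By \eqref{eq:N2}, $N_r(\xi_1-\alpha)\le(a/r)\|\xi\|_1$.

Every set $K$ of diameter $\le b$ satisfies $|\xi_2|(K)\le\sqrt Q$. This is clear if $K$ contains no good point. Otherwise, by maximality, $K\subseteq B(c,2b)$ for some $c\in C$, and we use that $c$ is good and $\xi_2$ vanishes on $B(c,a)$. Balls of radius $4r$ have diameter $\le b$, so \eqref{eq:N1} gives $N_r(\xi_2)^2\le\sqrt Q\,\|\xi\|_1$.
\end{proof}

\section{Proof of Proposition \ref{prop:config}}\label{sec:config}

Let $t\le R$, and let $\alpha=(\alpha_u)_{u\in\Omega}$ be a family of $2R$-separated vectors. Define measures on $X$ and on $X\times X$ by
$$\mu_\alpha=\sum_u\pi(u)|\alpha_u|,\qquad w_\alpha(x,y)=\one_{d(x,y)\le t}\sum_{u,v}p(u,v)\big(\alpha_u(x)\alpha_v(y)\big)_+ .$$
The measure $w_\alpha$ is symmetric. By the Cauchy--Schwarz inequality, the total masses of $\mu_\alpha$ and $w_\alpha$ are at most $M(\alpha)^{1/2}$ and $M(\alpha)$ respectively. The next lemma holds in any metric space.

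\begin{lem}\label{lem:hilbert}
For every partition $\PP$ of $X$,
$$V_R(\alpha)\le\gamma\big(D_t(\alpha)+2w_\alpha\{x\not\sim y\}\big)+2(\mu_\alpha\otimes\mu_\alpha)\{x\sim y,\ d(x,y)>R\}.$$
\end{lem}

\begin{proof}
Define a nonlinear map $F\colon\R[X]\to\ell^2(\PP\times\{+,-\})$ by
$$F(\beta)(P,\pm)=\|\beta^\pm\one_P\|_2 ,$$
where $\beta^\pm$ are the positive and negative parts of $\beta$. Then $\|F(\beta)\|=\|\beta\|_2$. For $2R$-separated $\beta,\beta'$ we have
$$\sum_{x\sim y,\ d(x,y)\le t}\big(\beta(x)\beta'(y)\big)_+\le\langle F(\beta),F(\beta')\rangle\le\sum_{x\sim y}\big(\beta(x)\beta'(y)\big)_+ .$$
The first inequality is Cauchy--Schwarz for each part and each sign, since the pairs involved form a matching. The second follows from $\|\cdot\|_2\le\|\cdot\|_1$. Therefore
\begin{align*}
\|F(\beta)-F(\beta')\|^2&\le\Delta_t(\beta,\beta')^2+2\sum_{x\not\sim y,\ d(x,y)\le t}\big(\beta(x)\beta'(y)\big)_+,\\
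\|F(\beta)-F(\beta')\|^2&\ge\Delta_R(\beta,\beta')^2-2\sum_{x\sim y,\ d(x,y)>R}|\beta(x)||\beta'(y)| .
\end{align*}
Take $\beta=\alpha_u$ and $\beta'=\alpha_v$. Average the first line against $p$ and the second against $\pi\otimes\pi$, and apply $\VV\le\gamma\EE$ to the Hilbert-valued map $u\mapsto F(\alpha_u)$.
\end{proof}

We now prove the proposition. Given $t$ and $0<\eps<1$, take $R$ from Lemma \ref{lem:partition}. Since \eqref{eq:control} is homogeneous, we may assume that $M(\alpha)=1$. Add to $w_\alpha$ a copy of $\mu_\alpha$ on the diagonal, add further mass on the diagonal to bring the total to $2$, and divide by $2$. This gives a $t$-local measure $w$ with $w_\alpha\le2w$ and $\mu_\alpha\le2m$. For the partition provided by Lemma \ref{lem:partition}, Lemma \ref{lem:hilbert} yields
$$V_R(\alpha)\le\gamma\big(D_t(\alpha)+4\eps\big)+8\eps\le\gamma\big(D_t(\alpha)+12\eps\big).$$
As $\eps$ is arbitrary, Proposition \ref{prop:config} follows.\qed

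\section{Proof of Proposition \ref{prop:linear}}\label{sec:linear}

\subsection{The norm}
Define scales by
$$r_0=1,\qquad R_j=R(2r_j,2^{-j}),\qquad r_{j+1}=2^{j+4}R_j .$$
Since $R_j\ge2r_j$, we have $r_{j+1}\ge2^{j+5}r_j$. On the space of $\xi\in\R[X]$ with $\sum_x\xi(x)=0$, put
\begin{equation}\label{eq:norm}
\|\xi\|^2=\|\xi\|_1^2+\sum_{j\ge1}\frac1j\,N_{r_j}(\xi)^2 .
\end{equation}
The series converges by \eqref{eq:N2}. Let $E$ be the completion. By \eqref{eq:N2} again,
$$\sum_{j\ge1,\ r_j\le d(x,y)}\frac1j\ \le\ \|\delta_x-\delta_y\|^2\ \le\ 4+d(x,y)^2\sum_{j\ge1}r_j^{-2}.$$
Fix $o\in X$. Since $\sum1/j$ diverges, $x\mapsto\delta_x-\delta_o$ is a coarse embedding into $E$. It is equivariant for the affine isometric action $g\cdot\xi=g_*\xi+\delta_{go}-\delta_o$ of the isometry group.

It remains to prove the Poincar\'e inequality. Fix $\Omega\in\GG$, and write $A=A(\Omega)$ and $\gamma=\gamma(\Omega)$. By density we may assume that $f$ takes finitely supported values. Let $\VV_j$ and $\EE_j$ be the quantities $\VV(f)$ and $\EE(f)$ computed with the seminorm $N_{r_j}$ if $j\ge1$, and with $\|\cdot\|_1$ if $j=0$. Take $c$ from Lemma \ref{lem:l1}, and put $\xi_u=f(u)-c$. Then
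\begin{equation}\label{eq:M}
M:=\sum_u\pi(u)\|\xi_u\|_1^2\le2\gamma^2\EE_0\qquad\text{and}\qquad\VV_1\le\VV_0\le4M .
\end{equation}

\subsection{From one scale to the next}
Fix $j\ge1$. Apply Lemma \ref{lem:cluster} to each $\xi_u$ with $a=r_{j-1}$ and $b=8r_{j+1}$. This gives $8r_{j+1}$-separated vectors $\alpha_u$ with $\|\alpha_u\|_1\le\|\xi_u\|_1$. Put
\begin{gather*}
Q_j(u)=\sum_{r_{j-1}<d(x,y)\le r_{j+2}}|\xi_u(x)||\xi_u(y)|,\\
e_j(u)=2^{-j}\|\xi_u\|_1+\Big(\sqrt{Q_j(u)}\,\|\xi_u\|_1\Big)^{1/2},\qquad\eta_j=\sum_u\pi(u)e_j(u)^2 .
\end{gather*}
As $2b\le r_{j+2}$ and $a/r_j\le2^{-j}$, both $N_{r_j}(\xi_u-\alpha_u)$ and $N_{r_{j+1}}(\xi_u-\alpha_u)$ are at most $e_j(u)$. Use Lemma \ref{lem:compare}(a) with $r=r_j$, and Lemma \ref{lem:compare}(b) with $r=r_{j+1}$ and $t=R_j\le2^{-j}r_{j+1}$. We get
\begin{align*}
\Delta_{2r_j}(\alpha_u,\alpha_v)&\le N_{r_j}(\xi_u-\xi_v)+e_j(u)+e_j(v),\\
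N_{r_{j+1}}(\xi_u-\xi_v)&\le\sqrt2\,\Delta_{R_j}(\alpha_u,\alpha_v)+e_j(u)+2e_j(v).
\end{align*}
Squaring and averaging,
$$D_{2r_j}(\alpha)\le3\EE_j+6\eta_j\qquad\text{and}\qquad\VV_{j+1}\le6V_{R_j}(\alpha)+15\eta_j .$$
The $\alpha_u$ are $2R_j$-separated, so \eqref{eq:control} gives $V_{R_j}(\alpha)\le A(D_{2r_j}(\alpha)+2^{-j}M)$. Hence
\begin{equation}\label{eq:step}
\VV_{j+1}\le A\big(18\,\EE_j+51\,\eta_j+6\cdot2^{-j}M\big).
\end{equation}

\subsection{Summing over the scales}
A distance lies in at most three of the intervals $(r_{j-1},r_{j+2}]$, so $\sum_jQ_j(u)\le3\|\xi_u\|_1^2$. Since $\sum1/j^2\le2$, the Cauchy--Schwarz inequality gives
$$\sum_{j\ge1}\frac{e_j(u)^2}{j}\le\frac23\|\xi_u\|_1^2+2\|\xi_u\|_1\sum_{j\ge1}\frac{\sqrt{Q_j(u)}}{j}\le\Big(\frac23+2\sqrt6\Big)\|\xi_u\|_1^2 .$$
Thus $\sum_j\eta_j/j\le6M$. Combining this with \eqref{eq:M} and \eqref{eq:step}, we conclude that
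\begin{align*}
\VV(f)=\VV_0+\VV_1+\sum_{j\ge1}\frac{\VV_{j+1}}{j+1}
&\le8M+18A\sum_{j\ge1}\frac{\EE_j}{j}+312\,AM\\
&\le18A\,\EE(f)+640A\gamma^2\EE_0\le700\,A\gamma^2\,\EE(f).
\end{align*}
This proves Proposition \ref{prop:linear}.\qed

\section{Main results: proofs of Theorems \ref{thm:main} and \ref{thm:general}, and their corollaries}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Propositions \ref{prop:config} and \ref{prop:linear} show that (i) implies (iii). Spectral spaces contain no weakly embedded expander, so (iii) implies (ii). A weak embedding of an expander followed by a coarse embedding is again a weak embedding, so (ii) implies (i).
\end{proof}

Corollary \ref{cor:groups} follows at once. Indeed, an isometric action of a finitely generated group is metrically proper exactly when its orbit maps are coarse embeddings.

\begin{proof}[Proof of Theorem \ref{thm:main}]
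In each dimension, choose a countable family that is dense, for the Banach--Mazur distance, among the spaces that are spectral with constant $700$. Let $\U$ be the $\ell^2$-sum of all these spaces, each repeated infinitely often. It is separable and reflexive. It is spectral with constant $700$, because $\VV$ and $\EE$ are additive over the summands. So a space that coarsely embeds into $\U$ contains no weakly embedded expander.

Conversely, let $X$ be locally finite with no weakly embedded expander. Let $S\subseteq E$ be its image under the embedding of Theorem \ref{thm:general}(iii). Bounded subsets of $S$ are finite. We embed $S$ into $\U$ by gluing along annuli, as in \cite{BL,O2}.

For $k\ge0$, let $E_k$ be the span of $\{v\in S:\|v\|\le2^{k+1}\}$. It is finite-dimensional and spectral with constant $700$. So there are linear maps $T_k$ from $E_k$ into distinct summands of $\U$ with $\|v\|\le\|T_kv\|\le2\|v\|$. We keep a further summand $\R$ in reserve. Put
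$$\psi_k(s)=\big(1-|\log_2(1+s)-k|\big)_+,\qquad\Theta(v)=\Big(\|v\|,\ \big(T_k(\psi_k(\|v\|)v)\big)_{k\ge0}\Big)\in\U .$$
Let $v,v'\in S$ with $s=\|v\|\ge s'=\|v'\|$. Then
$$\psi_k(s)v-\psi_k(s')v'=\psi_k(s)(v-v')+\big(\psi_k(s)-\psi_k(s')\big)v' ,$$
and the last term has norm at most $2(s-s')$. At most four indices $k$ contribute, and $\psi_k(s)\ge\frac12$ for one of them. It follows that
$$\tfrac16\|v-v'\|\le\|\Theta(v)-\Theta(v')\|\le25\|v-v'\| .$$
Hence $X$ coarsely embeds into $\U$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:relative}]
We recall what is needed from \cite[\S7]{AT1}. The box space consists of finite quotients $G_n=A_n\rtimes H_n$ of a group $G=\Z^2\rtimes\F_3$, where $A_n=(\Z/2^n\Z)^2$. The pair $(G,\Z^2)$ has relative Property T. The box space contains no weakly embedded expander, and it does not coarsely embed into any uniformly curved space. By Theorem \ref{thm:main} it has a coarse embedding $f$ into $\U$, so $\U$ is not uniformly curved.

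Suppose that $\varphi$ is a uniform embedding of the unit ball of $\U$ into a Hilbert space, that is, an injection such that $\varphi$ and $\varphi^{-1}$ are uniformly continuous. Then $\varphi$ is bounded. The group $\widehat G=(\Z^2\times\Z^2)\rtimes\F_3$ has Property T relative to $\Z^2\times\Z^2$, since each factor lies in a copy of $G$. Let $\widehat S$ be a finite generating set of $\widehat G$, and let $\widehat G_n=(A_n\times A_n)\rtimes H_n$. By \cite[Proposition 3(i)]{AT1}, there is $C$ such that
\begin{equation}\label{eq:rel}
\sum_{g\in\widehat G_n}\|F(gh)-F(g)\|^2\le C\sum_{g\in\widehat G_n,\ s\in\widehat S}\|F(gs)-F(g)\|^2
\end{equation}
for all $n$, all $h\in A_n\times A_n$ and all Hilbert-valued maps $F$.

Let $q_1,q_2\colon\widehat G_n\to G_n$ be the two projections, and put
$$v(g)=f(q_1g)-f(q_2g),\qquad u(g)=\frac{v(g)}{\max\{1,\|v(g)\|\}},\qquad F=\varphi\circ u .$$
The increments $v(gs)-v(g)$ are uniformly bounded. If $g$ is uniformly distributed, then so is $(q_1g)^{-1}q_2g$ in $A_n$, and hence $\|v(g)\|\to\infty$ in probability. Therefore $u(gs)-u(g)\to0$ in probability, and the right side of \eqref{eq:rel} is $o(|\widehat G_n|)$. Averaging over $h$, we see that the mean square distance from $F$ to its average on the cosets of $A_n\times A_n$ tends to $0$.

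The exchange $\iota$ of the two copies of $A_n$ preserves each coset. So $F(\iota g)-F(g)\to0$ in probability. But $u(\iota g)=-u(g)$, and $\|u(g)\|=1$ with probability tending to $1$. This contradicts the uniform continuity of $\varphi^{-1}$.
\end{proof}

\section{Proof of Theorem \ref{thm:allgroups}}\label{sec:groups}

Give $\Gamma$ a left-invariant word metric. For $n\ge2$, fix a graph $Y_n$ on $[n]=\{1,\dots,n\}$ of degree $\le d_0$ and expansion $h_0$. Given a permutation $\sigma_n$ of $[n]$, let $Z_n$ be obtained from $Y_n$ by joining each $u$ to $\sigma_n(u)$, discarding loops and repeated edges. The graphs $Z_n$ form an expander of degree at most $d:=d_0+2$, so $\gamma(Z_n)\le\gamma_0$ for some $\gamma_0$. By Proposition \ref{prop:linear}, it suffices to prove the following.

\begin{prop}\label{prop:random}
The permutations $\sigma_n$ can be chosen so that $(Z_n)_{n\ge2}$ controls configurations in $\Gamma$, with a constant $A$ independent of $n$.
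\end{prop}

The permutations are chosen at random. For related results on maps from random graphs into a fixed graph or group, see \cite{MN,TD}.

\subsection{A counting lemma}
Fix an integer $t\ge1$. Consider a finite set $\AAA\subseteq[n]\times\Gamma$ whose fibre over each $u\in[n]$ is $2t$-separated. We call its elements \emph{atoms}. A \emph{partner} of an atom $(u,x)$ over $v\in[n]$ is an atom $(v,y)$ with $d(x,y)\le t$; there is at most one. Let $b(\AAA)$ be the number of pairs consisting of an atom $(u,x)$ and a neighbour $v$ of $u$ in $Z_n$ over which this atom has no partner. We call $\AAA$ \emph{$\theta$-diffuse} if $[n]\times B(x,t)$ contains at most $\theta n$ atoms for every $x\in\Gamma$. Put $A_0=1+4/h_0$.

\begin{lem}\label{lem:count}
There is a sequence $(\sigma_n)$ with the following property. For all integers $t,k\ge1$ there is $0<\theta\le1$ such that, for all $n$, every $\theta$-diffuse set $\AAA$ as above with $|\AAA|\le kn$ satisfies
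$$|\AAA|\le A_0\,b(\AAA)+n/k .$$
The term $n/k$ can be omitted if $|\AAA|\le n/2$.
\end{lem}

\begin{proof}
Write $b=b(\AAA)$. Let $\mathcal K$ be the graph on $[n]\times\Gamma$ in which $(u,x)$ and $(v,y)$ are adjacent if $uv$ is an edge of $Y_n$ and $d(x,y)\le t$. It does not depend on $\sigma_n$, and its degree is at most $D=d_0|B(e,t)|$. Split $\AAA$ into connected components in $\mathcal K$. Call a component \emph{small} if it has at most $n/2$ atoms, and \emph{large} otherwise. There are at most $2k$ large components.

By the co-area formula, a function $g\colon[n]\to[0,\infty)$ supported on at most $n/2$ points satisfies
$$\sum_ug(u)\le h_0^{-1}\sum_{uv\text{ edge of }Y_n}|g(u)-g(v)| .$$
Apply this to the number of atoms of a small component over $u$, and sum over these components. We find that they contain at most $b/h_0$ atoms in total. This proves the last assertion.

Let $\nu(u)$ be the number of all atoms over $u$. Applying the same inequality to $(\nu-2k)_+$ shows that at most $2b/h_0$ atoms lie over vertices with $\nu(u)>4k$. At most $b$ atoms $(u,x)$ have no partner over $\sigma_n(u)$, and for at most $b/h_0$ atoms this partner lies in a small component. Altogether we have listed at most $A_0b$ atoms.

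Suppose that more than $n/k$ atoms remain. Then there are large components $\CC,\CC'$, possibly equal, and $\ell=\lceil n/(16k^4)\rceil$ atoms $(u_i,x_i)\in\CC$ with distinct $u_i$, each having a partner in $\CC'$ over $\sigma_n(u_i)$. Translating by $\Gamma$, we may assume that $x_1=e$. Then $\CC'$ meets $[n]\times B(e,t)$. By traversing a spanning tree, we see that a vertex of $\mathcal K$ lies in at most $(D+1)^{2kn}$ connected sets of size $\le kn$. So the number of choices for $\CC$, $\CC'$ and the set of $\ell$ atoms is at most
$$n^2\,|B(e,t)|\,(D+1)^{4kn}\,2^{kn}\le L^n ,$$
where $L$ does not depend on $n$ or $\theta$.

Fix such a choice with $\CC'$ being $\theta$-diffuse. Each $\sigma_n(u_i)$ must then lie in a prescribed set of size $\le\theta n$. For a uniformly random permutation, this has probability at most
$$\frac{(\theta n)^\ell}{n(n-1)\cdots(n-\ell+1)}\le(3\theta)^\ell .$$
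If $\theta$ is small enough in terms of $t$ and $k$, the total probability of failure is therefore at most $2^{-n}$. By the Borel--Cantelli lemma, almost surely, for each $(t,k)$ the conclusion fails for only finitely many $n$. Decrease $\theta$ so that $\theta n<1$ for those $n$. Then only the empty set is $\theta$-diffuse for them.
\end{proof}

\subsection{Proof of Proposition \ref{prop:random}}
Take $(\sigma_n)$ from Lemma \ref{lem:count}. As $\Delta_t$ is nonincreasing in $t$, it suffices to prove \eqref{eq:control} for integers $t$. Fix an integer $k\ge1$, let $\theta$ be given by the lemma, and put $R=(k/\theta)(2k+5)t$. Let $(\alpha_u)_{u\in[n]}$ be a family of $2R$-separated vectors with $M(\alpha)=1$. Then $\sum_u\|\alpha_u\|_1\le n$, so the set $\AAA=\{(u,x):|\alpha_u(x)|>1/k\}$ has at most $kn$ elements.

Call $x\in\Gamma$ \emph{heavy} if $[n]\times B(x,t)$ contains more than $\theta n$ atoms of $\AAA$. Let $H$ be a maximal $2t$-separated set of heavy points. Then $|H|\le k/\theta$, and every heavy point is within $2t$ of $H$. Consider the $k$ sets
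$$U_i=\{x:d(x,H)\le(3+i)t\},\qquad0\le i<k ,$$
which are empty if $H$ is. Two points at distance $\le t$ are separated by at most one $U_i$. So for one of these sets, which we call $U$, the pairs with exactly one point in $U$ have $w_\alpha$-measure at most $1/k$. Write $\alpha_u=\alpha'_u+\beta_u$ with $\alpha'_u=\alpha_u\one_U$, and put $J=\frac1n\sum_u\|\beta_u\|_2^2$. The definition of $\Delta$ gives
\begin{equation}\label{eq:split}
D_t(\alpha')+D_t(\beta)\le D_t(\alpha)+2/k,\qquad V_R(\alpha)\le V_R(\alpha')+2J .
\end{equation}

We first treat $\alpha'$. Divide $U$ into the classes of the equivalence relation on $U$ generated by $d(x,y)\le t$. Since $U$ is a union of at most $k/\theta$ balls of diameter $\le(2k+4)t$, each class has diameter at most $R$. Apply Lemma \ref{lem:hilbert} to $\alpha'$ and the partition formed by these classes and $\Gamma\setminus U$. Both error terms vanish, so
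\begin{equation}\label{eq:heavy}
V_R(\alpha')\le\gamma_0D_t(\alpha').
\end{equation}

We now bound $J$. Let $\AAA_s=\{(u,x):|\beta_u(x)|>s\}$. Then $|\AAA_s|\le n/s$ and $nJ=\int_0^\infty2s|\AAA_s|\,ds$. For $s\ge1/k$ we have $\AAA_s\subseteq\AAA$. Moreover $\AAA_s$ is then $\theta$-diffuse, because $B(x,t)\subseteq U$ for every heavy $x$. Use the bound $n/s$ for $s<1/k$, Lemma \ref{lem:count} for $1/k\le s<2$, and its last assertion for $s\ge2$. This gives
$$J\le\frac6k+\frac{A_0}n\int_0^\infty2s\,b(\AAA_s)\,ds .$$

The integral is a sum over ordered pairs $(u,v)$ of neighbours in $Z_n$. For $x\in\supp\beta_u$, let $c_x=|\beta_v(y)|$ if some $y\in\supp\beta_v$ is within $t$ of $x$, and $c_x=0$ otherwise. The pair $(u,v)$ contributes
$$\sum_{x\in\supp\beta_u}\big(\beta_u(x)^2-c_x^2\big)_+\le\Delta_t(\beta_u,\beta_v)\big(\|\beta_u\|_2+\|\beta_v\|_2\big),$$
by the Cauchy--Schwarz inequality. Since $p(u,v)=1/(dn)$, a second use of that inequality gives $J\le6/k+2dA_0\sqrt{J\,D_t(\beta)}$. Hence
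$$J\le12/k+4d^2A_0^2\,D_t(\beta).$$
Together with \eqref{eq:split} and \eqref{eq:heavy}, this yields
$$V_R(\alpha)\le A\big(D_t(\alpha)+26/k\big),\qquad\text{where }A=\gamma_0+8d^2A_0^2 .$$
The constant $A$ is independent of $n$, $t$ and $k$, and $k$ is arbitrary. This proves Proposition \ref{prop:random}, and with it Theorem \ref{thm:allgroups}.\qed

\section{Open problems}

\begin{itemize}
\item The space $\U$ is reflexive, but the space carrying the action in Corollary \ref{cor:groups} is built on the $\ell^1$-norm. Can the spaces in Corollary \ref{cor:groups} and Theorem \ref{thm:allgroups} be chosen reflexive?\smallskip
\item We made no attempt to optimize the factor $\gamma^3$. What is the smallest power of $\gamma$ for which Theorem \ref{thm:general} holds?\smallskip
\item Theorem \ref{thm:general} concerns all expanders at once. Given a metric space $X$ and one expander $(Z_n)$, when does $X$ coarsely embed into a Banach space satisfying a Poincar\'e inequality on $(Z_n)$? Proposition \ref{prop:linear} gives a sufficient condition.
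\end{itemize}

\end{document}
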